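# The chiral Yangian of a simple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex simple Lie algebra $\mathfrak g$ of rank at least two, we construct a vertex bialgebra whose Zhu algebra is Drinfeld's Yangian $Y(\mathfrak g)$ tensored with a polynomial ring. It is freely generated by one adjoint field and one invariant field of each positive weight, and it has a conformal vector. Outside type A it is the unique quantization of its classical limit, and the invariant fields cannot be removed. Its modules carry an action of the affine Yangian, which gives the PBW theorem for affine Yangians in non-simply-laced types as well.

## 1. Introduction

### Previous work

Zeng [Ze] constructs a vertex bialgebra whose Zhu algebra is the cotangent Yangian. That Yangian is the enveloping algebra of a Lie algebroid, so it can be chiralized with vertex algebroids. The method does not apply to Drinfeld's Yangian $Y(\mathfrak g)$.

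For $Y(\mathfrak g)$ itself, a chiral version is known in type A: the matrix-extended $\mathcal W_\infty$-algebra, constructed rigorously by Gaiotto, Rapčák and Zhou [GRZ]. Its orthosymplectic analogues lead to twisted Yangians [U, CKL]. The quantum vertex algebras of Etingof and Kazhdan [EK] are not local. To my knowledge, no chiral extension of $Y(\mathfrak g)$ was known in types B, C, D, E, F or G. We give a uniform construction in all types. It omits only $\mathfrak{sl}_2$, which belongs to the known type A family.

### Notation

Let $\mathfrak g$ be simple of rank at least 2, dimension $d$ and dual Coxeter number $h\ge3$. Normalize the invariant form by $(\theta,\theta)=2$, where $\theta$ is the highest root. Let $e_\nu$ be an orthonormal basis. In a vertex algebra, write $ab=a_{(-1)}b$ and $\square a=a\otimes1+1\otimes a$. A *vertex bialgebra* is a vertex algebra with a coassociative coproduct and a counit that are vertex algebra homomorphisms.

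Put $R=\mathbb C[t^{\pm1},u]$. By [Kas], the universal central extension of $\mathfrak g\otimes R$ is the toroidal Lie algebra
$$\mathfrak t=(\mathfrak g\otimes R)\oplus\mathfrak z,\qquad \mathfrak z=\Omega^1_R/dR,\qquad [xf,yg]=[x,y]fg+(x,y)\,g\,df .$$
The centre $\mathfrak z$ has basis $k=t^{-1}dt$ and $u^nt^mdt$ for $n\ge1$, $m\in\mathbb Z$. The fields
$$x^{(n)}(z)=\sum_m (xu^nt^m)z^{-m-1},\qquad K_n(z)=\sum_m(u^nt^mdt)z^{-m-1}$$
generate the vacuum vertex algebra $V(\mathfrak t)$, in which the modes with $m\ge0$ kill the vacuum. The level $K_0=k$ is an indeterminate. Declaring these generators primitive makes $V(\mathfrak t)$ a vertex bialgebra.

We use two gradings. The generators $x^{(n)}$ and $K_n$ have *degree* $n$, and *weights* $n+1$ and $n$ respectively. The parameter $\hbar$ has degree 1 and weight 0. Set
$$\omega(x)=\sum_\nu[x,e_\nu]\otimes e_\nu+\partial x\otimes k-k\otimes\partial x,\qquad \kappa=-\frac{h(h+1)(h-2)}{4(d-h-1)}\neq0 .\tag{1}$$

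### Results

**Theorem A.** There is a bigraded vertex bialgebra $\mathcal Y=\mathcal Y(\mathfrak g)$, free over $\mathbb C[\hbar]$, with the following properties.

1. $\mathcal Y/\hbar\mathcal Y\cong V(\mathfrak t)$. Thus $\mathcal Y$ is freely generated over $\mathbb C[\hbar,k]$ by a copy of $\mathfrak g\oplus\mathbb C$ in each weight $1,2,3,\dots$.
2. $\mathcal Y$ is generated by lifts $k,x,\phi,J(x)$ of $K_0,x^{(0)},K_1,x^{(1)}$, with defining relations (F) and (Y) of §2. The elements $k,x,\phi$ are primitive, and $\Delta J(x)=\square J(x)+\frac\hbar2\omega(x)$.
3. $\mathcal Y$ embeds in $\prod_{r\ge0}(L_1(\mathfrak g)\otimes\mathcal H)^{\otimes r}$. Here $L_1(\mathfrak g)$ is the simple affine vertex algebra of level one, and $\mathcal H$ is a rank one Heisenberg vertex algebra.
4. $\mathcal Y[\hbar^{-1}]$ has a conformal vector of central charge
$$c=k\Big(1+\frac d{h+1}\Big)-\frac{k^3-k}{\kappa}.$$

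In types ADE one has $\kappa=-|\Gamma|/4$, where $\Gamma\subset SL_2$ is the McKay subgroup.

**Theorem B.** There is an algebra isomorphism
$$\operatorname{Zhu}(\mathcal Y)\cong Y_\hbar(\mathfrak g)\otimes\mathbb C[k,z_1,z_2,\dots].$$
At level $k=0$ this is a tensor product of bialgebras, and the first factor carries Drinfeld's coproduct.

Let $\mathfrak c\subset\sum_{n\ge0}\mathbb C[\partial]K_n$ be a bigraded $\mathbb C[\partial]$-submodule, and put $V_{\mathfrak c}=V(\mathfrak t)/(\mathfrak c)$. A *quantization* of $V_{\mathfrak c}$ is a nonnegatively bigraded vertex bialgebra $W$, free over $\mathbb C[\hbar]$, with $W/\hbar W\cong V_{\mathfrak c}$, such that $\Delta-\Delta^{\rm op}$ sends homogeneous lifts of $x^{(1)}$ to $\hbar\omega(x)$.

**Theorem C.** Suppose $\mathfrak g$ is not of type A. Then $V_{\mathfrak c}$ has a quantization if and only if $\mathfrak c\subset\mathbb Ck$, and in that case every quantization is isomorphic to $\mathcal Y/(\mathfrak c)$. In particular, the centreless current vertex algebra of $\mathfrak g[u]$ has no quantization.

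**Theorem D.** The affine Yangian $Y(\hat{\mathfrak g})$ acts naturally on every $\mathcal Y|_{\hbar=1}$-module, and the two actions have the same submodules. These actions are jointly faithful, and $\operatorname{gr}Y(\hat{\mathfrak g})\cong U(\mathfrak t)$.

The last assertion is the PBW property. It is conjectured in general in [GRW2], and proved in simply laced affine types there and in [YZ].

We follow Drinfeld's idea [D1] of determining a defining relation by compatibility with the coproduct. The difficulty is to show that the relation does not collapse the algebra. In $L_1(\mathfrak g)\otimes\mathcal H$ the obstruction lies in a one-dimensional weight space, so it can be cancelled by choosing the Heisenberg level.

We often use the graded Nakayama lemma in this form: a map of nonnegatively graded $\mathbb C[\hbar]$-modules with torsion-free target is injective, or surjective, if it is so modulo $\hbar$.

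## 2. The defining relations

Let $X\subset\Lambda^2\mathfrak g$ be the kernel of the bracket, and let $S\subset S^2\mathfrak g$ be the kernel of the form. Thus $\Lambda^2\mathfrak g\cong\mathfrak g\oplus X$ and $S^2\mathfrak g\cong\mathbb C\oplus S$.

Choose a simple root $\alpha_i$ such that $\beta=\theta-\alpha_i$ is a root. Then $(\theta,\beta)=1$. By Kostant [Ko], the highest weight vectors of $X$ are the vectors $x_\theta\wedge x_\beta$ obtained in this way. There is one such $\beta$, except in type A, where two are exchanged by the diagram automorphism. So a single $\operatorname{Aut}\mathfrak g$-orbit spans $X$.

A *frame* in a vertex algebra over $\mathbb C[\hbar]$ consists of elements $k,\phi$ and elements $x,J(x)$ depending linearly on $x\in\mathfrak g$, such that
$$\begin{gathered}\partial k=0,\qquad [x_\lambda y]=[x,y]+\lambda(x,y)k,\\ [x_\lambda\phi]=0,\qquad [x_\lambda J(y)]=J([x,y])+\lambda(x,y)\phi.\end{gathered}\tag{F}$$
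The first relation makes $k$ central. For $w=\sum a_i\otimes b_i$, write
$$[J_\lambda J](w)=\sum[J(a_i)_\lambda J(b_i)],\qquad \langle w\rangle=\sum(a_i,b_i),$$
and similarly for other bilinear expressions.

**Lemma 1.** Given two vertex algebras with frames, the elements $\square k,\square x,\square\phi$ and $\square J(x)+\frac\hbar2\omega(x)$ form a frame in the tensor product. This operation is associative. For $w\in X\oplus S^2\mathfrak g$, the tensor product frame satisfies
$$[J_\lambda J](w)=\square[J_\lambda J](w)+\frac\hbar2\langle w\rangle(2\lambda\partial+\partial^2)\psi+\frac{\hbar^2}4[\omega_\lambda\omega](w),\tag{2}$$
where $\psi=\phi\otimes k-k\otimes\phi$.

*Proof.* In $[\square x_\lambda\,\omega(y)]$, the first term of $\omega$ contributes $\lambda(k\otimes[x,y]-[x,y]\otimes k)$ at order $\lambda$. The other two terms contribute the opposite, and their $\lambda^2$-terms cancel each other. Hence $[\square x_\lambda\,\omega(y)]=\omega([x,y])$, which gives (F).

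Both bracketings of a triple product give $\sum_iJ_i+\frac\hbar2\sum_{i<j}\omega_{ij}$.

For (2), put
$$P(a,b)=\sum_\nu\big(J([a,[b,e_\nu]])\otimes e_\nu-e_\nu\otimes J([a,[b,e_\nu]])\big).$$
Skew-symmetry gives $[J(a)_\lambda y]=J([a,y])+(a,y)(\lambda+\partial)\phi$. Therefore, modulo terms that are linear functions of $[a,b]$,
$$[\square J(a)_\lambda\,\omega(b)]\equiv P(a,b)+(a,b)(\lambda+\partial)^2\psi,$$
$$[\omega(a)_\lambda\,\square J(b)]\equiv-P(b,a)-(a,b)\lambda^2\psi .$$
Also $P(a,b)\equiv P(b,a)$. Adding the two lines gives (2). ∎

Let $\mathcal V\subset V(\mathfrak t)$ be the degree zero part, that is, the universal affine vertex algebra with indeterminate level. Symmetrization identifies it, as a coalgebra, with the symmetric coalgebra on its primitive elements $\mathbb C[\partial]\mathfrak g\oplus\mathbb Ck$.

We use a standard fact [D2]: every symmetric normalized 2-cocycle of a symmetric coalgebra equals $\Delta C-\square C$ for a unique $C\in\operatorname{Sym}^{\ge2}$.

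**Lemma 2.** For $w\in X\oplus S^2\mathfrak g$ there is a unique $C(w)=\sum_n\lambda^nC_n(w)\in\mathcal V[\lambda]$, with coefficients in $\operatorname{Sym}^{\ge2}$, such that
$$\Delta C(w)-\square C(w)=[\omega_\lambda\omega](w).\tag{3}$$
The map $C$ is $\operatorname{Aut}\mathfrak g$-equivariant, and $C_n(w)$ has weight $3-n$.

*Proof.* Put $B=[\omega_\lambda\omega](w)$. It is killed by the counit in either factor. It is symmetric because $\omega^{\rm op}=-\omega$. Give $\mathcal V[\hbar]$ the frame with $J=\phi=0$, and apply (2) to both bracketings of its tensor cube. This yields the cocycle identity
$$B_{12}+(\Delta\otimes1)B=B_{23}+(1\otimes\Delta)B.$$
So $C(w)$ exists and is unique. Uniqueness gives the remaining assertions. ∎

Explicitly, the component of $C$ in $\operatorname{Sym}^m$ is obtained by multiplying the two tensor factors of the corresponding component of $B$ and dividing by $2^m-2$.

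For a constant $\kappa$, call a frame a *Yangian frame* if
$$[\phi_\lambda\phi]=\kappa\hbar^2\lambda k,\qquad[\phi_\lambda J(x)]=\kappa\hbar^2\lambda x,\qquad[J_\lambda J](w)=\frac{\hbar^2}4C(w)\quad(w\in X).\tag{Y}$$
By (2), (3) and $[\square\phi_\lambda\,\omega(x)]=0$, a tensor product of Yangian frames with the same $\kappa$ is a Yangian frame.

Let $\mathcal H$ be the Heisenberg vertex algebra over $\mathbb C[\hbar]$ with $[\phi_\lambda\phi]=\kappa\hbar^2\lambda$. Put
$$E=L_1(\mathfrak g)\otimes\mathcal H,\qquad k=1,\qquad J(x)=\phi x .$$

**Lemma 3.** There is exactly one $\kappa$ for which this is a Yangian frame.

*Proof.* Only the last relation of (Y) needs checking. By equivariance it suffices to take $w=a\otimes b-b\otimes a$ with $a=x_\theta$ and $b=x_\beta$.

The vectors of $L_1(\mathfrak g)$ of Cartan weight $\theta+\beta$ and conformal weight $n$ have affine weight $\Lambda_0+\theta+\beta-n\delta$. This weight pairs to 1 with the long real root $\theta-2\delta$. Reflection in that root sends it to $\Lambda_0+\beta-(n-2)\delta$.

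By integrability, this weight space is zero for $n\le2$ and one-dimensional for $n=3$. In the latter case, $\mathfrak{sl}_2$-theory shows that it is spanned by $a_{(-2)}b$. Hence $C(w)$ maps to $c_0\,a_{(-2)}b$ for a number $c_0$ independent of $\kappa$.

It also follows that $a_{(n)}b=0$ for $n\ge-1$. So $[J_\lambda J](w)=2\kappa\hbar^2a_{(-2)}b$ in $E$, and the relation holds exactly when $\kappa=c_0/8$. ∎

From now on $\kappa$ denotes this number. We prove in §5 that it is given by (1).

## 3. A presentation of the toroidal Lie algebra

**Lemma 4.** Let $c_1,c_2,c_3$ be bilinear maps from $\mathfrak g\times\mathfrak g$ to a vector space, satisfying
$$c_1([y,z],x)+c_2([z,x],y)+c_3([x,y],z)=0 .$$
Then they vanish on $X\oplus S$ and agree on $\Lambda^2\mathfrak g$.

*Proof.* We may assume they are scalar valued and write $c_i(x,y)=(x,D_iy)$. The hypothesis becomes
$$[D_1x,y]+[x,D_2y]=-D_3^*[x,y].$$
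Leger and Luks [LL] prove that, for simple $\mathfrak g$ of rank at least 2, any identity $[Dx,y]+[x,D'y]=D''[x,y]$ forces $D\in\operatorname{ad}\mathfrak g+\mathbb C$. By cyclic symmetry, $D_i=\operatorname{ad}a_i+s_i$ for each $i$. Setting $x=y=e_\nu$ and summing gives $2h(a_1-a_2)=0$. Likewise $a_2=a_3$. ∎

Subscripts on $\mathfrak t$, $\mathfrak z$ and $R$ denote degree.

**Proposition 5.** The Lie algebra $\mathfrak t$ is generated by $\mathfrak t_0\oplus\mathfrak t_1$ subject only to the following relations:

- the brackets $[\mathfrak t_0,\mathfrak t_0]$ and $[\mathfrak t_0,\mathfrak t_1]$ are those of $\mathfrak t$;
- $\mathfrak z_1$ is central;
- $\sum_l[a_lut^i,b_lut^j]=0$ for all $\sum_l a_l\otimes b_l\in X$ and $i,j\in\mathbb Z$.

*Proof.* Let $\tilde{\mathfrak t}$ be the graded Lie algebra so presented. It is perfect and locally finite under $\mathfrak g$, and it surjects onto $\mathfrak t$. Suppose the kernel $N$ is nonzero, and let $n\ge2$ be its lowest degree. We identify $\tilde{\mathfrak t}$ with $\mathfrak t$ in degrees below $n$.

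It suffices to show that $\mathfrak g$ acts trivially on $N_n$. Then so does $\mathfrak t_0$, which $\mathfrak g$ generates as an ideal. Thus $\tilde{\mathfrak t}/N_{>n}$ is a perfect central extension of $\mathfrak t$. Since $\mathfrak t$ is a universal central extension, this forces $N_n=0$.

*Step 1: for $0<m<n$, the space $\mathfrak z_m$ commutes with $\mathfrak g\otimes R_{n-m}$ in $\tilde{\mathfrak t}$.* For $m=1$ this is a relation. For $m\ge2$, the space $\mathfrak z_m$ is spanned by forms $g\,df$ with $f,g$ of positive degree. Choose orthonormal $x,y$ in the Cartan subalgebra. Then $g\,df=[xf,xg]$, and both $xf$ and $xg$ commute with $y\otimes R_{n-m}$, because these brackets have degree below $n$. So $g\,df$ commutes with $y\otimes R_{n-m}$, and by equivariance with all of $\mathfrak g\otimes R_{n-m}$.

Consequently $\tilde{\mathfrak t}_n$ is spanned by the images of the equivariant maps $c_{f,g}(x,y)=[xf,yg]$, where $f,g$ are monomials of positive degree with $fg\in R_n$. We have $c_{f,g}=c_{g,f}$ on $\Lambda^2\mathfrak g$ and $c_{f,g}=-c_{g,f}$ on $S^2\mathfrak g$. We claim:

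$(*)$ The map $c_{f,g}$ vanishes on $X\oplus S$, and its restriction to $\Lambda^2\mathfrak g$ depends only on $fg$.

Given $(*)$, the module $\tilde{\mathfrak t}_n$ is the sum of a trivial module and a copy of $\mathfrak g\otimes R_n$ that maps isomorphically onto $\mathfrak g\otimes R_n\subset\mathfrak t_n$. So $N_n$ is trivial, as required.

*Step 2: $(*)$ for $n\ge3$.* For monomials $f,g,l$ of positive degree, the Jacobi identity and Step 1 show that $c_{gl,f}$, $c_{lf,g}$, $c_{fg,l}$ satisfy the hypothesis of Lemma 4. So they vanish on $X\oplus S$. Taking $f=u$ gives $c_{ug,l}=c_{gl,u}$ on $\Lambda^2\mathfrak g$. This proves $(*)$.

*Step 3: $(*)$ for $n=2$.* Write $c_{ij}=c_{ut^i,ut^j}$. Let $I_0\subset\mathfrak g\otimes\mathfrak g$ be the common kernel of the $c_{ij}$. Let $I_1$ consist of those $w$ for which $c_{ij}(w)$ depends only on $i+j$. Both are submodules stable under the flip, and $X\subset I_0\subset I_1$.

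For $w\in I_0$ and $x\in\mathfrak g$,
$$0=[xt,c_{ij}(w)]-[x,c_{i,j+1}(w)]=(c_{i+1,j}-c_{i,j+1})\big((\operatorname{ad}x\otimes1)w\big).$$
Hence $(\operatorname{ad}\mathfrak g\otimes1)I_0\subset I_1$.

Let $s$ be a symmetric bilinear form vanishing on $I_1$. For fixed $x$, the alternating form $s([x,a],b)+s([b,x],a)$ in $a,b$ vanishes on $X$, so it factors through $[a,b]$. By Lemma 4, $s$ vanishes on $S$. Thus $S\subset I_1$. Since $c_{ij}=-c_{ji}$ on $S$, we get $S\subset I_0$.

In particular $x_\theta\otimes x_\theta\in I_0$, so $[x_{-\theta},x_\theta]\otimes x_\theta\in I_1$. This tensor has nonzero bracket, so $\Lambda^2\mathfrak g\subset I_1$. This proves $(*)$. ∎

## 4. Construction of $\mathcal Y$

Each $E^{\otimes r}$ has a Yangian frame with $k=r$ and
$$J(x)=\sum_i\phi_ix_i+\frac\hbar2\sum_{i<j}\sum_\nu[x,e_\nu]_i(e_\nu)_j+\frac\hbar2\sum_i(r+1-2i)\,\partial x_i,\tag{4}$$
where subscripts indicate tensor factors. **Define $\mathcal Y$** as the vertex $\mathbb C[\hbar]$-subalgebra of the bigraded product $\prod_{r\ge0}E^{\otimes r}$ generated by the diagonal frame. It is graded and torsion-free, hence free.

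*Proof of Theorem A(1)–(3).*

*Spanning.* Let $W$ be any vertex algebra generated by a Yangian frame. Modulo $\hbar$, the modes of $k,x,\phi,J(x)$ satisfy the relations of Proposition 5. So $\mathfrak t$ acts on $W/\hbar W$. The vacuum is cyclic. It is killed by $\mathfrak g[t]$ and $u\mathfrak g[t]$, which generate all the modes with $m\ge0$. This gives a surjection $V(\mathfrak t)\to W/\hbar W$. It intertwines generating fields, so it is a vertex algebra homomorphism.

*Independence.* Put $\bar E=E/\hbar E$. We show that the composite
$$V(\mathfrak t)\to\mathcal Y/\hbar\mathcal Y\to\prod_r\bar E^{\otimes r}\tag{5}$$
is injective.

The assignments $x^{(n)}\mapsto\phi^nx$ and $K_n\mapsto\phi^n$ define an action of $\mathfrak t$ on $\bar E$. By (4), the action on $\bar E^{\otimes r}$ is its tensor power. Let $\mathfrak n$ be the span of the negative modes other than $k$. It maps injectively to the positive weight part of $\bar E$, with image spanned by the derivatives of the $\phi^nx$ and of the $\phi^n$, $n\geq 1$.

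Write a nonzero $v\in V(\mathfrak t)\cong\operatorname{Sym}(\mathfrak n)[k]$ as $\sum_{j\le p}v_j(k)$, with $v_j\in\operatorname{Sym}^j(\mathfrak n)[k]$ and $v_p\neq0$. Choose $r\ge p$ with $v_p(r)\ne0$. In $\bar E^{\otimes r}$, take the component of the image of $v$ that has positive weight in exactly the first $p$ factors. It is the image of the symmetrization of $v_p(r)$, so it is nonzero.

Thus (5) is injective, and $\mathcal Y/\hbar\mathcal Y\cong V(\mathfrak t)$. By Nakayama's lemma, homogeneous lifts of $x^{(n)}$ and $K_n$ generate $\mathcal Y$ freely.

*Presentation.* Let $W$ have a Yangian frame. Give $W[s]$ the frame $(k,x,s\phi,sJ)$, let $\hbar$ act as $s\hbar$, and grade by powers of $s$. Let $\mathcal Y'\subset\mathcal Y\times W[s]$ be generated by the diagonal frame.

The surjections $V(\mathfrak t)\to\mathcal Y'/\hbar\mathcal Y'\to\mathcal Y/\hbar\mathcal Y$ compose to an isomorphism. So $\mathcal Y'\cong\mathcal Y$ by Nakayama's lemma. Projecting to $W[s]$ and setting $s=1$ gives a homomorphism $\mathcal Y\to W$ preserving frames. Hence (F) and (Y) are defining relations.

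*Coproduct.* Apply this universal property to $\mathcal Y\otimes\mathcal Y$ and to $\mathbb C[\hbar]$ with the zero frame. This gives the coproduct and counit. Their axioms hold on generators by Lemma 1. ∎

The universal property also gives an involution $\sigma$ of $\mathcal Y$ that fixes $\hbar,k,x$ and negates $\phi,J(x)$.

## 5. The constant $\kappa$ and the conformal vector

Let $\Omega=\sum_\nu\operatorname{ad}e_\nu\otimes\operatorname{ad}e_\nu$ and $\mu(a\otimes b)=ab$. The weight two part of $\mathcal V$ is $\mathcal V_2=\big(\mu(S^2\mathfrak g)\oplus\partial\mathfrak g\big)[k]$.

**Lemma 6.** For $w\in S^2\mathfrak g$,
$$C_1(w)\equiv\tfrac12\,\mu\big((\Omega^2+(h+2k)\Omega)w\big)\pmod{\partial\mathfrak g[k]} .$$

*Proof.* We compare components of weight $(1,1)$ in (3). Write $k_1=k\otimes1$ and $k_2=1\otimes k$. For $q\in S^2\mathfrak g[k]$, this component of $\Delta\mu(q)$ is $2q(k_1+k_2)$. Elements of $\partial\mathfrak g[k]$ contribute nothing.

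In $\omega(a)_{(1)}\omega(b)$, the first terms of the two $\omega$'s contribute
$$\sum_{\nu,\nu'}[[a,e_\nu],[b,e_{\nu'}]]\otimes[e_\nu,e_{\nu'}].$$
The pairing of this tensor with $x\otimes y$ is $\operatorname{tr}(axby)$, with the trace taken in the adjoint representation. Moreover
$$\operatorname{tr}(axby)=\operatorname{tr}(axyb)+h([a,x],[b,y])=\big((\Omega^2+h\Omega)(a\otimes b),\,x\otimes y\big).$$

The cross terms, computed from $(\partial a)_{(1)}=-a_{(0)}$ and $a_{(1)}\partial b=[a,b]$, contribute $(k_1+k_2)\,\Omega(a\otimes b+b\otimes a)$. The remaining terms have no $(1,1)$ component. The total on $w$ is $(\Omega^2+h\Omega+2(k_1+k_2)\Omega)w$. ∎

*Proof of formula (1) for $\kappa$.* For $w\in S^2\mathfrak g$, in $E$ we have
$$(J_{(1)}J)(w)=\kappa\hbar^2\mu(w)+\langle w\rangle\phi^2.\tag{6}$$

Now let $w\in S$. By Theorem A(1), the part of $\mathcal Y$ of weight 2 and degree 2 is spanned over $\mathbb C[k]$ by invariants, by the $\sigma$-odd elements $\hbar J(x)$ and $\hbar\phi x$, and by $\hbar^2\mathcal V_2$. The element $(J_{(1)}J)(w)$ is $\sigma$-even and has no invariant component. So it lies in $\hbar^2\mathcal V_2$. By (2) and (3), it differs from $\frac{\hbar^2}4C_1(w)$ by a primitive element, which must lie in $\hbar^2\partial\mathfrak g$.

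In weight two, the kernel of $\mathcal V|_{k=1}\to L_1(\mathfrak g)$ is the image under $\mu$ of the irreducible summand of highest weight $2\theta$. On that summand $\Omega=2$. Comparing (6) with Lemma 6 therefore gives
$$(\Omega-2)\big(\Omega^2+(h+2)\Omega-8\kappa\big)=0\quad\text{on }S.\tag{7}$$
This is Vogel's well-known cubic identity.

On $\mathfrak g\otimes\mathfrak g$ the traces of $\Omega,\Omega^2,\Omega^3$ are $0$, $4h^2d$ and $-2h^3d$. The operator $\Omega$ acts by $0$ on $X$, by $-h$ on $\mathfrak g\subset\Lambda^2\mathfrak g$, and by $-2h$ on invariants. So the traces of $1,\Omega,\Omega^2,\Omega^3$ on $S$ are
$$\tfrac12(d+2)(d-1),\qquad h(d+2),\qquad h^2(3d-4),\qquad h^3(8-d).$$
Taking the trace of (7) and dividing by $d+2$ gives $2h(h+1)(h-2)=8\kappa(h+1-d)$. This is (1). ∎

*Proof of Theorem A(4).* Put $\Sigma=\sum_\nu e_\nu e_\nu$. Lemma 6 and equivariance give $C_1(\sum e_\nu\otimes e_\nu)=h(h-2k)\Sigma$. Define
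$$T=\frac1{2\kappa d}\Big(\hbar^{-2}\sum_\nu J(e_\nu)_{(1)}J(e_\nu)-\frac{h(h-2k)}4\,\Sigma\Big).$$
By (2) and (3), $\Delta T=\square T+\partial\psi/(2\kappa\hbar)$.

Formula (1) says that $\kappa-h(h-2)/4=\kappa d/(h+1)$. So by (6), the image of $T$ in $E[\hbar^{-1}]$ is the standard conformal vector
$$T_E=\frac{\phi^2}{2\kappa\hbar^2}+\frac{\Sigma}{2(h+1)}.$$
Its image in the $r$-th tensor power is therefore
$$\sum_iT_{E,i}+\frac1{2\kappa\hbar}\sum_i(r+1-2i)\,\partial\phi_i.\tag{8}$$
This is a conformal vector inducing the weight grading. Since $\sum_i(r+1-2i)^2=(r^3-r)/3$, its central charge is $r\big(1+\frac d{h+1}\big)-\frac{r^3-r}\kappa$. The claim follows from Theorem A(3). ∎

We record two facts about $L_1=T_{(2)}$. By (8), $L_1\phi_i=-\hbar(r+1-2i)$, and then (4) shows that $L_1$ kills $k,x,\phi,J(x)$. Hence $L_1$ preserves $\mathcal Y$. Modulo $\hbar$ it also kills every $K_n$, whose image under (5) is $\sum_i\phi_i^n$.

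## 6. The Zhu algebra

We recall Drinfeld's presentation [D1]; see [GRW1] for the PBW property and the comparison with the current presentation. In rank at least 2, $Y_\hbar(\mathfrak g)$ is generated by $U(\mathfrak g)$ and elements $J(x)$, with relations
$$[x,J(y)]=J([x,y]),\qquad[J,J](w)=\hbar^2D(w)\quad(w\in X).$$
Here $D:X\to U(\mathfrak g)$ is an explicit equivariant map. The algebra is free over $\mathbb C[\hbar]$ and reduces to $U(\mathfrak g[u])$. Its coproduct is $\Delta J(x)=\square J(x)+\frac\hbar2\omega'(x)$, where $\omega'(x)=\sum_\nu[x,e_\nu]\otimes e_\nu$.

**Lemma 7.** For $p\ge1$, the $\mathfrak g[u]$-module $\mathfrak g[u]^{\otimes p}$ has no nonzero invariants. For $p\ge2$, every 1-cocycle $c:\mathfrak g[u]\to S^p(\mathfrak g[u])$ with $c(\mathfrak g)=0$ is a coboundary.

*Proof.* Write $M=\mathfrak g[u]^{\otimes p}=\mathfrak g^{\otimes p}[u_1,\dots,u_p]$ and $\mathbb K=\mathbb C(u_1,\dots,u_p)$. A tensor product of adjoint evaluation modules has no invariants if one evaluation point differs from all the others. This proves the first assertion.

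Extend $c$ linearly to $\mathfrak g\otimes\mathbb K[u]$, with values in the irreducible module $M_{\mathbb K}$ of dimension $d^p$. Let $I$ be the ideal generated by $\prod_i(u-u_i)$. The restriction of $c$ to $\mathfrak g\otimes I$ is a module map that factors through $\mathfrak g\otimes I/I^2$. That module is a sum of $d$-dimensional modules, so the restriction is zero.

Thus $c$ factors through a semisimple Lie algebra. By Whitehead's lemma, $c(\xi)=\xi\cdot m$ for a unique $m\in M_{\mathbb K}$. This $m$ is symmetric and $\mathfrak g$-invariant.

If $m$ has a pole along an irreducible divisor, its leading coefficient is an invariant over the residue field of that divisor. By the first paragraph, this requires $p=2$ and the divisor $u_1=u_2$. In that case $m=f(u_1,u_2)\sum e_\nu\otimes e_\nu$ with $f$ symmetric, so the pole has even order. But regularity of $c(xu)$ makes $(u_1-u_2)f$ regular. So there is no pole, and $m\in M$. ∎

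*Proof of Theorem B.* Put $A=\operatorname{Zhu}(\mathcal Y)$. In a Zhu algebra [Zh],
$$[\partial a]=-\operatorname{wt}(a)[a],\qquad[a][b]-[b][a]=\sum_j\binom{\operatorname{wt}a-1}{j}[a_{(j)}b].$$

If a vertex algebra is freely generated by elements of positive weight, the ordered monomials in their classes form a basis of its Zhu algebra [DK]. Applying this at all specializations of $(\hbar,k)$ shows that these monomials, which span $A$, form a $\mathbb C[\hbar,k]$-basis.

For $n+m>0$, the central term of $[x^{(n)}{}_\lambda y^{(m)}]$ is $(x,y)\big(\lambda+\frac n{n+m}\partial\big)K_{n+m}$. It contributes zero to the Zhu commutator. Hence
$$A/\hbar A=U(\mathfrak g[u])\otimes\mathbb C[K_0,K_1,\dots].$$

*The Yangian.* In $A$ we have $[x,J(y)]=J([x,y])$. For $w\in X$ we have $[J,J](w)=\hbar^2D'(w)$, where $D'=\frac14[C_0+C_1]\in U(\mathfrak g)[k]$.

The class of $\omega(x)$ is $\omega'(x)+\epsilon_x$, where $\epsilon_x=k\otimes x-x\otimes k$. For commuting $a,b$, the bracket $[\epsilon_a,\omega'(b)]$ is symmetric in $a,b$. So for $w=x_\theta\wedge x_\beta$, equation (3) gives
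$$\Delta D'(w)-\square D'(w)=\tfrac14[\omega',\omega'](w).$$
Applying Drinfeld's coproduct to his relation gives the same equation for $D(w)$, because the terms linear in $\hbar$ cancel as in Lemma 1. Thus $D(w)-D'(w)$ is primitive of Cartan weight $\theta+\beta$, and so it is zero.

Therefore $D=D'$, and we obtain a homomorphism $Y_\hbar(\mathfrak g)\to A$. It is injective by Nakayama's lemma. Call its image $Y$.

*An anti-involution.* The operator $e^{L_1}(-1)^{L_0}$ induces an anti-involution of the Zhu algebra [Zh]. It commutes with $\sigma$, since $\sigma T=T$. Their composite $\tau$ is a $\mathbb C[\hbar]$-linear, degree-preserving anti-involution of $A$. By the end of §5,
$$\tau(x)=-x,\qquad\tau(J(x))=-J(x),\qquad\tau(K_n)\equiv K_n\pmod\hbar .$$
So on $A/\hbar A=\bigoplus_pS^p(\mathfrak g[u])\otimes\mathbb C[K_0,K_1,\dots]$, it acts by $(-1)^p$.

*Central lifts.* Choose a homogeneous lift $z$ of $K_n$ that is fixed by $\tau$ and commutes with $\mathfrak g$. Suppose $[z,Y]\subset\hbar^NA$; this holds for $N=1$.

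The reduction of $\hbar^{-N}[z,\cdot\,]$ is a 1-cocycle $\mathfrak g[u]\to A/\hbar A$ vanishing on $\mathfrak g$. Its values are fixed by $\tau$, so only even $p$ occur. The component $p=0$ vanishes because $\mathfrak g[u]$ is perfect. Only finitely many components occur because $\mathfrak g[u]$ is finitely generated.

By Lemma 7, the cocycle is $\xi\mapsto[\xi,m]$ for some $m$ of degree $n-N$ that is fixed by $\tau$ and commutes with $\mathfrak g$. Lift $m$ with the same properties and replace $z$ by $z+\hbar^Nm$. This increases $N$. The corrections vanish once $N>n$, so we obtain a lift $z_n$ commuting with $Y$. Take $z_0=k$.

Let $Z$ be the centralizer of $Y$ in $A$. By Lemma 7 and the lifts just constructed, $Z/\hbar Z=\mathbb C[K_0,K_1,\dots]$. The involution $\tau$ preserves $Z$ and is trivial modulo $\hbar$, so it is trivial on $Z$. Since $\tau$ reverses products, $Z$ is commutative. Nakayama's lemma now gives $Z=\mathbb C[\hbar,k,z_1,z_2,\dots]$ and $A=Y\otimes_{\mathbb C[\hbar]}Z$.

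*Level zero.* Set $k=0$. Then $\epsilon_x=0$, so $\Delta$ restricts to Drinfeld's coproduct on $Y$. By Lemma 7 and Nakayama's lemma, the centralizer of $\Delta(Y)$ in $A\otimes A$ is $Z\otimes Z$. Hence $\Delta(Z)\subset Z\otimes Z$. ∎

## 7. Uniqueness

*Proof of Theorem C.* By Theorem A, $\mathcal Y$ and $\mathcal Y/(k)$ are quantizations. Conversely, let $W$ quantize $V_{\mathfrak c}$. Its degree zero part is $\mathcal V$ or $\mathcal V/(k)$, and its weight zero part is $\mathfrak g$-invariant.

Every nonzero homogeneous primitive element of $W$ is a power of $\hbar$ times a primitive element with nonzero reduction. So primitive elements generate only trivial and adjoint $\mathfrak g$-modules. Those of adjoint type and weight 1 lie in $\mathbb C[\hbar]\mathfrak g$. Those of adjoint type and weight 2 lie in $\mathbb C[\hbar]\partial\mathfrak g$, since no lift of $x^{(1)}$ is primitive. Outside type A, the module $X\oplus S$ has no trivial or adjoint summand.

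*Step 1: a frame.* Choose a homogeneous equivariant lift $J(x)$ of $x^{(1)}$. Then $\hbar^{-1}(\Delta J-\square J)-\frac12\omega$ is a symmetric normalized cocycle of degree zero, hence a coboundary. After correcting $J$, we have $\Delta J=\square J+\frac\hbar2\omega$.

By the first computation in Lemma 1, $x_{(1)}J(y)$ is primitive. So it equals $(x,y)\phi+c_1\hbar[x,y]$, where $\phi$ is a primitive invariant lift of $K_1$. Replacing $J(y)$ by $J(y)-c_1\hbar\,\partial y$ makes $c_1=0$.

We have $x_{(1)}\phi=0$ because the weight zero part is invariant. Then $[x,y]_{(2)}=[x_{(1)},y_{(1)}]$ kills $J(\mathfrak g)$. Thus (F) holds.

*Step 2: the relations, with an unknown constant.* By (2) and (3), $[J_\lambda J](w)-\frac{\hbar^2}4C(w)$ is primitive for $w\in X\oplus S$. Hence it vanishes.

The elements $\phi_{(n)}J(x)$ are also primitive, so
$$[\phi_\lambda J(x)]=\hbar^2(c_2\,\partial x+\kappa'\lambda x)$$
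for constants $c_2,\kappa'$. Applying $y_{(1)}$ gives $c_2=0$ and $[\phi_\lambda\phi]=\kappa'\hbar^2\lambda k$.

*Step 3: $\kappa'=\kappa$.* The element $J(a)_{(2)}J(b)$ has weight 1. So it equals $\hbar^2q(k)[a,b]$ plus $(a,b)$ times an invariant, for some polynomial $q$.

For $w=\sum a_i\otimes b_i\in S$, apply $x_{(1)}$ to the relation $(J_{(1)}J)(w)=\frac{\hbar^2}4C_1(w)$. The commutator formula gives
$$\tfrac14x_{(1)}C_1(w)=\sum_i\big(q(k)[[x,a_i],b_i]+2\kappa'(x,a_i)b_i\big).$$
The right side is the contraction of $(2\kappa'-q(k)\Omega)w$ with $x$. The left side is the same in $W$ as in $\mathcal Y$, or in $\mathcal Y/(k)$ if $k\in\mathfrak c$.

The operator $\Omega$ is not scalar on $S$, since it has eigenvalue 2 and trace $h(d+2)\ne2\dim S$. Comparing the two algebras therefore gives $\kappa'=\kappa$. By Theorem A(2) and Nakayama's lemma, we get a surjective bialgebra map $\mathcal Y\to W$.

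*Step 4: the centre survives.* The derivation $\phi_{(0)}$ kills the generators of $W$, so it is zero and $\phi_{(1)}$ is a derivation. By (Y), $(\kappa\hbar^2)^{-1}\phi_{(1)}$ preserves $W$ and agrees on generators with $\partial_u$ modulo $\hbar$. Hence the ideal $(\mathfrak c)$ is stable under $\partial_u$, which sends $K_n$ to $nK_{n-1}$.

If $\mathfrak c\not\subset\mathbb Ck$, it follows that $\partial^mK_1\in(\mathfrak c)$ for some $m$. Then $\hbar^{-1}\partial^m\phi$ is an invariant primitive element of degree zero and positive weight, so it vanishes. This contradicts $[\phi_\lambda J(x)]=\kappa\hbar^2\lambda x\neq0$.

So $\mathfrak c\subset\mathbb Ck$, and $\mathcal Y/(\mathfrak c)\cong W$ by Nakayama's lemma. ∎

## 8. The affine Yangian

Let $\hat{\mathfrak g}=\mathfrak t_0$, with Cartan subalgebra $\hat{\mathfrak h}=\mathfrak h\oplus\mathbb Ck$ and generators $x_i^\pm,h_i$ normalized by $(x_i^+,x_i^-)=1$ and $h_i=[x_i^+,x_i^-]$.

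By [GNW, Theorem 2.13], $Y(\hat{\mathfrak g})$ is generated by $U(\hat{\mathfrak g})$, elements $x_{i1}^\pm$ of $\hat{\mathfrak h}$-weight $\pm\alpha_i$, and elements $\tilde h_i$ of weight zero. The remaining relations are $[\tilde h_i,\tilde h_j]=0$ and
$$\begin{gathered}[\tilde h_i,x_j^\pm]=\pm(\alpha_i,\alpha_j)x_{j1}^\pm,\qquad[x_{i1}^+,x_j^-]=[x_i^+,x_{j1}^-]=\delta_{ij}\big(\tilde h_i+\tfrac12h_i^2\big),\\ [x_{i1}^\pm,x_j^\pm]-[x_i^\pm,x_{j1}^\pm]=\pm\tfrac12(\alpha_i,\alpha_j)(x_i^\pm x_j^\pm+x_j^\pm x_i^\pm).\end{gathered}\tag{9}$$
For the loop filtration there is a surjection $U(\mathfrak t)\to\operatorname{gr}Y(\hat{\mathfrak g})$ sending $x_i^\pm ut$ to the symbol of $x_{i1}^\pm$ [MRY; GRW2, §§2, 4].

*Proof of Theorem D.* Set $\hbar=1$. On a $\mathcal Y$-module, put $\mathsf J(xt^m)=J(x)_{(m+1)}$ and $\mathsf J(k)=\phi_{(0)}$. The operator $\phi_{(0)}$ is central. By (F),
$$[xt^m,\mathsf J(yt^n)]=\mathsf J([x,y]t^{m+n})+m(x,y)\phi_{(m+n)}.\tag{10}$$

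Following Drinfeld and [GNW], for $a\in\hat{\mathfrak h}$ put
$$v_a=\tfrac12\sum_{\alpha>0}\alpha(a)x_{-\alpha}x_\alpha,\qquad q_j^+=\tfrac12\sum_{\alpha>0}[x_{-\alpha},x_j^+]x_\alpha,\qquad q_j^-=\tfrac12\sum_{\alpha>0}x_{-\alpha}[x_j^-,x_\alpha].$$
The sums run over dual bases of the affine root spaces and are finite on each vector.

By [Kac, Lemma 2.4], the tensor $\mathsf R=\sum_{\alpha>0} x_{-\alpha}\otimes x_\alpha$ satisfies $[\square x_j^+,\mathsf R]=h_j\otimes x_j^+$ and $[\square x_j^-,\mathsf R]=-x_j^-\otimes h_j$. These give
$$[v_a,x_j^\pm]=\pm\alpha_j(a)q_j^\pm,\qquad[q_i^+,x_j^-]=[x_i^+,q_j^-]=\delta_{ij}\big(v_{h_i}-\tfrac12h_i^2\big),$$
$$[q_i^\pm,x_j^\pm]-[x_i^\pm,q_j^\pm]=\mp\tfrac12(\alpha_i,\alpha_j)(x_i^\pm x_j^\pm+x_j^\pm x_i^\pm).$$
Put $H_a=\mathsf J(a)-v_a$. Together with (10), these identities show that $\tilde h_i=H_{h_i}$ and $x_{j1}^\pm=\mathsf J(x_j^\pm)-q_j^\pm$ satisfy (9).

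*The Cartan relation.* It remains to prove $[H_a,H_b]=0$ for $a,b\in\mathfrak h$. For any frame,
$$[\mathsf J(a),v_b]=\tfrac12\sum_{\alpha>0}\alpha(a)\alpha(b)\big(x_{-\alpha}\mathsf J(x_\alpha)-\mathsf J(x_{-\alpha})x_\alpha\big)$$
is symmetric in $a,b$. Therefore
$$[H_a,H_b]=[\mathsf J(a),\mathsf J(b)]+[v_a,v_b].\tag{11}$$
The tensor $w=\frac12(a\otimes b-b\otimes a)$ lies in $X$. So on $\mathcal Y$-modules, (11) equals
$$\Xi=\tfrac14\big(C_0(w)_{(2)}+C_1(w)_{(1)}\big)+[v_a,v_b].$$
This is an element of the completion $\prod_\gamma U(\hat{\mathfrak n}_-)_{-\gamma}\,U(\hat{\mathfrak h})\,U(\hat{\mathfrak n}_+)_\gamma$.

Now apply (11) to $\mathcal V\otimes\mathcal V$ with the frame $J=\frac12\omega$, $\phi=0$. There
$$H_a=-\square v_a+\tfrac12\epsilon_a-\sum_{\alpha>0}\alpha(a)\,x_{-\alpha}\otimes x_\alpha ,$$
and (3) gives
$$\Delta\Xi-\square\Xi=[H_a,H_b]-\square[v_a,v_b].$$
Every term on the right has strictly negative root degree in the first tensor factor and strictly positive root degree in the second. The left side is symmetric under the flip. So both sides vanish, and $\Xi$ is primitive. The PBW factorization is a coalgebra isomorphism, so $\Xi\in\hat{\mathfrak h}$.

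Modulo the closed left ideal generated by $t\mathfrak g[t]$, the element $\Xi$ becomes $D(w)+[v_a^0,v_b^0]$ by §6. Here $v_a^0$ is the part of $v_a$ coming from roots of $\mathfrak g$. In $Y(\mathfrak g)$ this expression equals $[J(a)-v_a^0,J(b)-v_b^0]$. It vanishes, because both entries lie in the commutative Cartan subalgebra of the current presentation [GRW1]. The reduction is injective on $\hat{\mathfrak h}$, so $\Xi=0$. Thus $Y(\hat{\mathfrak g})$ acts.

*Submodules.* A subspace stable under $Y(\hat{\mathfrak g})$ is stable under $\hat{\mathfrak g}$, hence under the $q_j^\pm$, and hence under the $\mathsf J(x_j^\pm)$. By (10) it is stable under all modes of $J$ and $\phi$. The converse is clear.

*Faithfulness and PBW.* Restore $\hbar$. Let $F_N$ be the quotient of the Heisenberg mode algebra by the left ideal generated by the $\phi_{(m)}$ with $m>N$. Then $M=\bigoplus_{N\ge0}L_1(\mathfrak g)\otimes F_N$ is an $E$-module, graded by degree and free over $\mathbb C[\hbar]$.

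In quotients of $M/\hbar M$, the field $\phi(z)$ can be specialized to any Laurent polynomial $p(z)$. Then $xf$ acts as $x\otimes f(t,p(t))\in\hat{\mathfrak g}$, which is nonzero for some $p$ when $xf\ne0$. The form $g\,dt$ acts as $\operatorname{Res}g(t,p(t))\,dt$. If this vanishes for every $p$, varying $p$ gives $\partial_ug=0$, and then $g\,dt$ is exact.

So $\mathfrak t$ acts faithfully on $M/\hbar M$. Tensor powers of a faithful representation separate the elements of the enveloping algebra [GRW2, Appendix A]. Hence $U(\mathfrak t)$ acts faithfully on $\bigoplus_r(M/\hbar M)^{\otimes r}$.

This space is the associated graded of the filtered $Y(\hat{\mathfrak g})$-module $\bigoplus_rM^{\otimes r}|_{\hbar=1}$. The symbol of $x_{j1}^\pm$ acts on it as $x_j^\pm ut$. So the faithful action of $U(\mathfrak t)$ factors through $\operatorname{gr}Y(\hat{\mathfrak g})$. It follows that $U(\mathfrak t)\cong\operatorname{gr}Y(\hat{\mathfrak g})$ and that $Y(\hat{\mathfrak g})$ acts faithfully. ∎
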